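\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remarkstar}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\logit}{logit}

\title{Finite block structure for entropy maximizing graphons}
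\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study graphons that maximize entropy under constraints on subgraph
densities. Kenyon, Radin, Ren and Sadun conjectured that they are
multipodal, that is, step functions with finitely many blocks. For edge
density $\rho$ and triangle density $\tau$, we prove this at every interior
point with $\tau\ge\rho^3$ and, for each $\rho$, at almost every
$\tau<\rho^3$. For every graph $H$, all minimizers of the upper tail problem
for the dense random graph $G(n,p)$ are multipodal, with nested blocks.
Multipodality also holds for lower tails of cliques and for exponential
random graph models built from cliques with coefficients of either sign.
The proofs treat the rows of an optimizer as stationary solutions of an
analytic nonlocal equation.
\end{abstract}

\section{Introduction}\label{sec:intro}

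We consider the constrained entropy problem
\begin{equation}\label{eq:micro}
 s_H(\rho,\tau)=\max\{S(W):\ t(K_2,W)=\rho,\ t(H,W)=\tau\},\qquad 0<\rho<1.
\end{equation}
Here $W$ is a graphon, that is, a symmetric measurable function
$W:\Omega^2\to[0,1]$ on a standard probability space $(\Omega,\mu)$, and
\[
 t(H,W)=\int\prod_{ab\in E(H)}W(x_a,x_b)\prod_{a\in V(H)}d\mu(x_a),\qquad
 S(W)=\iint h(W)\,d\mu\,d\mu,
\]
with $h(u)=-u\log u-(1-u)\log(1-u)$. The space may vary with $W$. This does
not change the problem, since every standard probability space is a
measure-preserving image of $[0,1]$. Graphs are finite, simple and nonempty,
and have no isolated vertices. The graph $H$ has $m\ge2$ edges. For fixed
$\rho$, the feasible values of $\tau$ fill an interval $[\tau_-,\tau_+]$
containing $\rho^m$.

Two related problems are treated at the same time. For $0<p<1$, let
\[
 I_p(W)=-S(W)-t(K_2,W)\log\frac p{1-p}-\log(1-p)
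\]
be the relative entropy. The upper and lower tail problems are
\begin{equation}\label{eq:tails}
 \min\{I_p(W):t(H,W)\ge\tau\},\qquad \min\{I_p(W):t(H,W)\le\tau\}.
\end{equation}
For pairwise nonisomorphic graphs $H_1,\dots,H_q$ and real
$\beta_1,\dots,\beta_q$, the exponential random graph model leads to
\begin{equation}\label{eq:ergm}
 \max\{S(W)+P(W)\},\qquad P(W)=\sum_{i=1}^q\beta_i\,t(H_i,W).
\end{equation}
All these extrema are attained, and the optimizers describe typical large
graphs in the corresponding ensembles; see \cite{RS13}, \cite{CV} and
\cite{CD}, respectively.

A graphon is \emph{multipodal} if $\Omega$ has a finite measurable partition
into blocks such that $W$ equals a constant $p_{ij}$ almost everywhere on the
product of the $i$th and $j$th blocks. It is \emph{nested} if the blocks can
be chosen and numbered so that $p_{ij}$ is strictly increasing in each index.
Constant graphons are nested.

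The \emph{row} of $W$ at $x$ is $w_x=W(x,\cdot)$. We write
$\langle\cdot,\cdot\rangle$ for the inner product of the Hilbert space in
use, $\D$ for the open unit disc, and
\[
 \sigma(u)=\frac1{1+e^{-u}},\qquad \Sigma=\pi i(2\mathbb Z+1).
\]
Thus $\Sigma$ is the set of poles of $\sigma$, and $\logit=-h'$ is the inverse
of $\sigma$ on $(0,1)$. The gradient $\nabla t(H,W)$ is the bounded symmetric
kernel for which $\frac d{d\varepsilon}t(H,W+\varepsilon\psi)|_{\varepsilon=0}
=\langle\nabla t(H,W),\psi\rangle$ for all bounded symmetric $\psi$.

The optimization in \eqref{eq:micro}--\eqref{eq:ergm} is infinite
dimensional, and its Euler--Lagrange equation has solutions that are not step
functions (Example~\ref{ex:periodic}). Must an optimizer nevertheless be
multipodal? Theorems~\ref{thm:micro} and~\ref{thm:tails} and
Corollary~\ref{cor:ergm} give a positive answer in the cases listed there.

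\subsection{Assumptions on the optimizer}

The following conditions refer to a function $P$ as in \eqref{eq:ergm}.
\begin{itemize}[leftmargin=2.8em]
\item[(O1)] $W=\sigma\bigl(\sum_i\beta_i\nabla t(H_i,W)\bigr)$ almost
everywhere.
\item[(O2)] There is a possibly empty set $\cI\subset\{1,\dots,q\}$ such that
the kernels $\nabla t(H_i,W)$, $i\in\cI$, are linearly independent, and $W$
maximizes $S+P$ among all graphons $W'$ with $t(H_i,W')=t(H_i,W)$ for
$i\in\cI$.
\end{itemize}
For \eqref{eq:micro} and \eqref{eq:tails}, the $\beta_i$ include Lagrange
multipliers. Their existence is proved in Section~\ref{sec:multipliers}.

\subsection{Assumptions on the coefficients}

We use either of two conditions.
\begin{itemize}[leftmargin=2.8em]
\item[(P1)] $\beta_i\ge0$ whenever $H_i\ne K_2$.
\item[(P2)] For some $r\ge3$, the complete graph $K_r$ has a nonzero
coefficient in $P$. Every other graph with a nonzero coefficient has maximum
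degree at most $r-1$ and has no two adjacent vertices of degree $r-1$.
\end{itemize}
Condition (P2) does not restrict the signs. It holds for every linear
combination of clique densities other than a multiple of $t(K_2,\cdot)$. It
also holds for the model with edges, two-stars and triangles when the
triangle coefficient is nonzero.

\subsection{Previous results}

Radin and Sadun \cite{RS13,RS15} began the study of \eqref{eq:micro} for
$H=K_3$. They found the optimizers on the boundary of the feasible region and
on the segment $\rho=1/2$, $\tau\le1/8$. Every optimizer observed in the
computations of \cite{RRS,KRRSphases} is multipodal. Kenyon, Radin, Ren and
Sadun \cite{KRRS} conjectured that this is a general property of constrained
entropy maximizers, and proved it for stars. For triangles it has been proved
in special regions: just above the curve $\tau=\rho^3$ \cite{KRRSbip}, just
below it \cite{NRS1}, in a symmetric two-block phase \cite{NRS2}, and near
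the boundary \cite{RS24}. These proofs identify the optimizer by starting
from a known one.

Chatterjee and Varadhan \cite{CV} derived the upper tail problem and showed
that its minimizers need not be constant. Lubetzky and Zhao \cite{LZ}
determined when they are constant for regular $H$, and Zhao \cite{Zhao}
studied the lower tail. The structure of the nonconstant minimizers is posed
as an open problem in \cite{LZ,Chatterjee}.

For \eqref{eq:ergm}, Chatterjee and Diaconis \cite{CD} proved that maximizers
are constant under (P1), and that they can be nonconstant for a negative
triangle coefficient. Eldan and Gross \cite{EG} approximated exponential
random graphs by mixtures of block models, with a number of blocks that
depends on the accuracy. We are not aware of an earlier proof of exact
multipodality for triangles outside special parameter regions.

Our starting point comes from a different subject. Hu \cite{Hu} studied a
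nonlocal bistable equation whose stationary states solve $U-f(U)=J*U$. He
wrote the linearization as a compact perturbation of an invertible operator,
used the analytic finite-dimensional reduction of Simon \cite{Simon}, and
used positivity of the kernel to isolate ordered stationary states. We apply
this scheme to the rows of an optimizer. For edges and triangles, (O1) says
that every row solves
\[
 \logit w(y)-\beta_1=3\beta_2\int W(y,y')w(y')\,d\mu(y'),
\]
an equation of the same form in which $W$ itself is the kernel.

Several further ideas are borrowed. The metric space of rows is due to
Lov\'asz and Szegedy \cite{LS}. Lemma~\ref{lem:first} is a vertex variation of
the kind used by Razborov \cite{Razborov}; for entropy it appears in
\cite{RS24} as maximality of the ``worth'' of a column. The continuation of an
ordered arc in Proposition~\ref{prop:ordered} is a known device for analytic
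monotone systems \cite{JY}. Lemma~\ref{lem:continuation} is in the spirit of
Calabi's extension theorem \cite{Calabi}, and Lemma~\ref{lem:rigidity} adapts
the rigidity argument of Imayoshi and Shiga \cite{IS}.

\subsection{Known results used in the proofs}

Besides the uniformization and Picard theorems, we need the following facts
from complex analysis.

\begin{theoremA}[Fatou, Riesz, Privalov; see \cite{Zygmund}]
Let $f$ be holomorphic on $\D$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.7em]
\item If $f$ is bounded, it has radial limits almost everywhere. If these
vanish on a set of positive measure, then $f\equiv0$.
\item If $f$ is bounded in a Stolz angle at each point of a measurable set
$E\subset\partial\D$, it has a finite radial limit at almost every point of
$E$.
\end{enumerate}
\end{theoremA}

\begin{theoremB}[\cite{GR,Kobayashi}]
Complex spaces are understood to be reduced.
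\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.7em]
\item The common zero set of any family of holomorphic functions on a domain
in $\C^n$ is an analytic set.
\item A complex space is locally connected and is a locally finite union of
closed irreducible components. A nonempty level set of a nonconstant
holomorphic function on an irreducible space of dimension $n$ has pure
dimension $n-1$. An irreducible space of dimension one is the image of a
connected Riemann surface under a proper holomorphic map with finite fibers.
\item On a connected complex space $Y$, the Kobayashi pseudodistance $d_Y$ is
finite and continuous.
\end{enumerate}
\end{theoremB}

\begin{remarkstar}
Recall that $d_Y(y,y')$ is the infimum of $\sum_jd_\D(a_j,b_j)$, where $d_\D$
is the Poincar\'e distance. The infimum is over finite chains of holomorphic
maps $g_j:\D\to Y$ with $g_1(a_1)=y$, $g_j(b_j)=g_{j+1}(a_{j+1})$, and last
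point $y'$.
\end{remarkstar}

\subsection{Main results}

We begin with a structure theorem that covers all three problems.

\begin{theorem}\label{thm:structure}
Let $W$ satisfy \textup{(O1)--(O2)}.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.7em]
\item Under \textup{(P1)}, $W$ is multipodal and nested.
\item Under \textup{(P2)}, $W$ is multipodal.
\end{enumerate}
\end{theorem}

For the constrained problem, this has the following consequence.

\begin{theorem}\label{thm:micro}
Let $0<\rho<1$ and $\tau_-<\tau<\tau_+$, and let $W$ be any maximizer in
\eqref{eq:micro}.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.7em]
\item If $H=K_3$ and $\tau\ge\rho^3$, then $W$ is multipodal and nested.
\item If $H$ is complete and $s_H(\rho,\cdot)$ is differentiable at $\tau$,
then $W$ is multipodal.
\item If $H$ is arbitrary, $\tau>\rho^m$, and $s_H(\rho,\cdot)$ is
differentiable at $\tau$, then $W$ is multipodal and nested.
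\end{enumerate}
For each $H$ and $\rho$, the function $s_H(\rho,\cdot)$ is differentiable at
almost every $\tau\in(\tau_-,\tau_+)$.
\end{theorem}

The next two results have no exceptional parameter values.

\begin{theorem}\label{thm:tails}
Let $0<p<1$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.7em]
\item For every $H$ and $p^m<\tau<1$, each minimizer of the upper tail
problem in \eqref{eq:tails} is multipodal and nested.
\item For complete $H$ and $0<\tau<p^m$, each minimizer of the lower tail
problem in \eqref{eq:tails} is multipodal.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:ergm}
Under \textup{(P2)}, every maximizer in \eqref{eq:ergm} is multipodal.
\end{corollary}

We do not prove the conjecture of \cite{KRRS} in full. For triangles, a null
set of values $\tau<\rho^3$ is left open. Negative multipliers are treated
only under (P2). Section~\ref{sec:remarks} locates both restrictions in the
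proof.

Section~\ref{sec:basic} places the rows in a compact subset of a locally
finite-dimensional analytic set and derives two optimality conditions.
Section~\ref{sec:ordered} proves Theorem~\ref{thm:structure}(i) from the
first. Section~\ref{sec:complex} proves part (ii) from the second, by
continuing the rows into the complex domain. The remaining results are
deduced in Section~\ref{sec:multipliers}. Section~\ref{sec:remarks} contains
remarks and an example.

\section{Basic properties and compactness}\label{sec:basic}

Conditions (O1)--(O2) are in force in
Sections~\ref{sec:basic}--\ref{sec:complex}.

\subsection{The space of rows}

Write $c\sim a$ for adjacency. For distinct vertices $a,b$ of a graph $H$ and
bounded complex functions $z,z'$ on $\Omega$, set
\[
 \Lambda_{H,a,b}(z,z')=\int\prod_{\substack{c\sim a\\c\ne b}}z(x_c)
 \prod_{\substack{c\sim b\\c\ne a}}z'(x_c)
 \prod_{cd\in E(H-a-b)}W(x_c,x_d)\prod_{c\ne a,b}d\mu(x_c).
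\]
Summing over ordered pairs of adjacent vertices, define
\begin{equation}\label{eq:Lambda}
 \Lambda=\frac12\sum_i\beta_i\sum_{(a,b):\,ab\in E(H_i)}\Lambda_{H_i,a,b}.
\end{equation}
This is a symmetric polynomial in $(z,z')$, real on real functions.
Condition (O1) reads
\begin{equation}\label{eq:EL}
 W(x,y)=\sigma\bigl(\Lambda(w_x,w_y)\bigr).
\end{equation}

\begin{lemma}\label{lem:rows}
The graphon $W$ is almost everywhere the pullback, under a measure-preserving
map, of a graphon with the following properties. The space is compact and
metric, the measure has full support, the kernel is continuous and satisfies
\eqref{eq:EL} everywhere, and distinct points have distinct rows.
\end{lemma}

\begin{proof}
Let $\mu'$ be the image of $\mu$ under the map $x\mapsto w_x\in L^2(\mu)$, and
let $\Omega'$ be its support. The elements of $\Omega'$ take values in
$[0,1]$, and on such functions $\Lambda$ is Lipschitz for the $L^2$ norm.
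Hence $W'(z,z')=\sigma(\Lambda(z,z'))$ is continuous on
$\Omega'\times\Omega'$. By \eqref{eq:EL}, $W(x,y)=W'(w_x,w_y)$ almost
everywhere. The identity
\begin{equation}\label{eq:row-identity}
 z(y)=\sigma\bigl(\Lambda(z,w_y)\bigr)\quad\text{for a.e. }y
\end{equation}
holds for $\mu'$-almost every $z$, and by continuity in $L^2(\mu)$ for every
$z\in\Omega'$. Thus the row $W'(z,\cdot)$ pulls back to $z$. It follows that
distinct points have distinct rows and that $W'$ satisfies \eqref{eq:EL}
everywhere.

Let $z_n\in\Omega'$ converge weakly in $L^2(\mu)$. Then all tensor powers of
$z_n$ converge weakly, so $\Lambda(z_n,w_y)$ converges for each fixed $y$. By
\eqref{eq:row-identity} and dominated convergence, $z_n$ converges in norm.
Since $\Omega'$ is closed and bounded, it is compact.
\end{proof}

Pullback preserves entropy, densities, and conditions (O1)--(O2). We may
therefore assume that $(\Omega,\mu,W)$ itself has the properties in
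Lemma~\ref{lem:rows}. In particular, $W$ is bounded away from $0$ and $1$.
\emph{Multipodality will follow once $\Omega$ is shown to be finite.}

\subsection{Fredholm operators and the analytic reduction}

Let $X=C(\Omega;\C)$ with the supremum norm $\|\cdot\|$. We identify
$x\in\Omega$ with $w_x\in X$. Define
\[
 \cL(z)(y)=\Lambda(z,w_y),\qquad G(z)=z\bigl(1+e^{-\cL(z)}\bigr)-1,\qquad
 \cZ=\{z\in X:G(z)=0\}.
\]
The map $G:X\to X$ is holomorphic. A function $z$ lies in $\cZ$ exactly when
$\cL(z)$ omits $\Sigma$ and $z=\sigma(\cL(z))$. Hence $\Omega\subset\cZ$,
every element of $\cZ$ omits the values $0$ and $1$, and real elements of
$\cZ$ take values in $(0,1)$.

\begin{lemma}\label{lem:fredholm}
The set $\cZ$ is closed, and its bounded subsets are relatively compact. For
$z_0\in\cZ$, the space
\begin{equation}\label{eq:kernel}
 \cN=\{\eta\in X:\eta=z_0(1-z_0)\,D\cL(z_0)\eta\}
\end{equation}
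is finite dimensional. There are a bounded projection $\Pi$ onto $\cN$ and a
holomorphic map $\varphi$ from a neighborhood of $0$ in $\cN$ into $X$ with
\[
 \varphi(\zeta)=z_0+\zeta+O(\|\zeta\|^2),\qquad \Pi(\varphi(\zeta)-z_0)=\zeta,
\]
such that $z=\varphi(\Pi(z-z_0))$ for all $z\in\cZ$ near $z_0$. If $z_0$ is
real, $\Pi$ and $\varphi$ can be chosen to preserve real functions.
\end{lemma}

\begin{proof}
Closedness follows from continuity of $G$. For $\|z\|\le R$,
\[
 |\cL(z)(y)-\cL(z)(y')|\le C_R\|w_y-w_{y'}\|,
\]
and the same bound holds for $D\cL(z)\eta$ when $\|\eta\|\le1$. By the
Arzel\`a--Ascoli theorem, $\cL$ maps bounded sets to relatively compact sets,
and $D\cL(z)$ is compact. If $z\in\cZ$ and $\|z\|\le R$, then
$z=(1+e^{-\cL(z)})^{-1}$ with $|1+e^{-\cL(z)}|\ge1/R$. This proves the
compactness assertion.

Since $z_0e^{-\cL(z_0)}=1-z_0$, we have the factorization
\[
 DG(z_0)=z_0^{-1}\bigl(\mathrm{Id}-z_0(1-z_0)D\cL(z_0)\bigr).
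\]
Thus $DG(z_0)$ is Fredholm with kernel $\cN$. Choose bounded projections
$\Pi$ onto its kernel and $\Pi'$ onto its range. The holomorphic implicit
function theorem solves $\Pi'G(z_0+\zeta+\Psi)=0$ uniquely for small
$\Psi=\Psi(\zeta)\in\ker\Pi$, with $\Psi(0)=0$ and $D\Psi(0)=0$. Set
$\varphi(\zeta)=z_0+\zeta+\Psi(\zeta)$. For real $z_0$, choose projections
that commute with complex conjugation.
\end{proof}

\subsection{Variation of the vertex measure}

By (O2), there are continuous real symmetric kernels $\psi_j$, $j\in\cI$,
with $\langle\nabla t(H_i,W),\psi_j\rangle=\delta_{ij}$ for $i,j\in\cI$. Let
$\mu_\varepsilon$ be a family of signed measures of mass one, affine in
$\varepsilon$, with $\mu_0=\mu$. For small $\varepsilon$ and $\xi\in\R^{\cI}$,
let $F(\varepsilon,\xi)$ be the value of $S+P$ for the measure
$\mu_\varepsilon$ and the kernel $W+\sum_j\xi_j\psi_j$. The implicit function
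theorem gives a smooth curve $\xi(\varepsilon)$ with $\xi(0)=0$ along which the
densities of $H_i$, $i\in\cI$, are constant. By (O1) and (O2),
\begin{equation}\label{eq:variation}
 \partial_\xi F(0,0)=0,\qquad
 F(\varepsilon,\xi(\varepsilon))\le F(0,0)\quad\text{whenever }\mu_\varepsilon\ge0.
\end{equation}

For a vertex $a$ of $H$ and $z\in X$, define the polynomial
\[
 t_a(H;z)=\int\prod_{c\sim a}z(x_c)\prod_{cd\in E(H-a)}W(x_c,x_d)
 \prod_{c\ne a}d\mu(x_c).
\]
For continuous $w:\Omega\to[0,1]$, set
\[
 \Phi(w)=2\int h(w)\,d\mu+\sum_i\beta_i\sum_{a\in V(H_i)}t_a(H_i;w).
\]
If $0<w<1$, then \eqref{eq:Lambda} gives
\begin{equation}\label{eq:DPhi}
 D\Phi(w)\eta=2\int\bigl(\cL(w)-\logit w\bigr)\eta\,d\mu.
\end{equation}
So the real elements of $\cZ$ are critical points of $\Phi$.

\begin{lemma}\label{lem:first}
Every row $w_x$ maximizes $\Phi$ among continuous functions
$\Omega\to[0,1]$.
\end{lemma}

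\begin{proof}
Given $w$, adjoin a point $*$ to $\Omega$. Put $W(*,y)=w(y)$ and $W(*,*)=0$,
and extend each $\psi_j$ by zero. Take
$\mu_\varepsilon=(1-\varepsilon)\mu+\varepsilon\delta_*$. By
\eqref{eq:variation},
\[
 0\ge\partial_\varepsilon F(0,0)=\Phi(w)-\int\Phi(w_x)\,d\mu(x).
\]
The continuous function $x\mapsto\Phi(w_x)$ is therefore bounded above by its
mean. Since $\mu$ has full support, it equals its mean everywhere.
\end{proof}

\begin{lemma}\label{lem:second}
There is a symmetric continuous polynomial $N$ on $X\times X$, real on real
functions, such that the kernel
\[
 \bigl(1-W(x,y)\bigr)\,e^{-N(w_x,w_y)}
\]
is positive semidefinite on $\Omega$.
\end{lemma}

\begin{proof}
\noindent\textit{Step 1. The second variation.}
Take $\mu_\varepsilon=(1+\varepsilon f)\mu$, where $f$ is real and bounded
with $\int f\,d\mu=0$. All derivatives of $F$ below are evaluated at $(0,0)$.
By \eqref{eq:variation},
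\begin{equation}\label{eq:second-variation}
 F_{\varepsilon\varepsilon}+2\sum_jF_{\varepsilon\xi_j}\xi_j'(0)
 +\sum_{i,j}F_{\xi_i\xi_j}\xi_i'(0)\xi_j'(0)\le0.
\end{equation}
In $F_{\varepsilon\varepsilon}$, the factors $f$ are placed at an ordered pair
of distinct vertices. By \eqref{eq:Lambda} and \eqref{eq:EL}, the adjacent
pairs contribute the kernel $2W\logit W$. The entropy contributes $2h(W)$,
and $h(u)+u\logit u=-\log(1-u)$. Hence
\[
 F_{\varepsilon\varepsilon}=\iint\bigl[-2\log(1-W(x,y))+N_0(w_x,w_y)\bigr]
 f(x)f(y)\,d\mu\,d\mu,
\]
where $N_0$ is the sum of $\beta_i\Lambda_{H_i,a,b}$ over all $i$ and all
ordered pairs of distinct nonadjacent vertices of $H_i$.

\smallskip
\noindent\textit{Step 2. The correction terms are polynomial.}
Differentiating the constraints gives
\[
 \xi_j'(0)=-\int A_j(w_x)f(x)\,d\mu(x),\qquad
 A_j=\sum_{a\in V(H_j)}t_a(H_j;\cdot).
\]
Next, let $\nabla P_\varepsilon$ be the gradient of $P$ at $W$ for the measure
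$\mu_\varepsilon$. Then
\[
 \partial_{\xi_j}F(\varepsilon,0)
 =\iint\psi_j\,\bigl(\nabla P_\varepsilon-\logit W\bigr)\,
 d\mu_\varepsilon\,d\mu_\varepsilon.
\]
The bracket vanishes at $\varepsilon=0$, so only the derivative of
$\nabla P_\varepsilon$ contributes to $F_{\varepsilon\xi_j}$. In each resulting
term, one edge carries $\psi_j$, and $f$ is placed at a vertex outside that
edge. The variable $x$ of this vertex enters only through factors
$W(x,\cdot)$. Thus $F_{\varepsilon\xi_j}=\int B_j(w_x)f(x)\,d\mu(x)$ for a
continuous polynomial $B_j$ on $X$ that is real on real functions. Neither
$A_j$, $B_j$ nor $F_{\xi_i\xi_j}$ depends on $f$. Define
\[
 2N=N_0-\sum_j(A_j\otimes B_j+B_j\otimes A_j)
 +\sum_{i,j}F_{\xi_i\xi_j}A_i\otimes A_j,
\]
and put $u(x,y)=\log(1-W(x,y))-N(w_x,w_y)$. Then
\eqref{eq:second-variation} becomes $\iint u(x,y)f(x)f(y)\,d\mu\,d\mu\ge0$.

\smallskip
\noindent\textit{Step 3. Exponentiation.}
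Since $u$ is continuous and $\mu$ has full support, we may replace $f\mu$ by
any finite combination of point masses with total mass zero. For fixed
$x_0$, the kernel $u(x,y)-u(x,x_0)-u(x_0,y)+u(x_0,x_0)$ is therefore positive
semidefinite. By the Schur product theorem, so is its exponential, and hence
so is $e^u$. This last step is Schoenberg's argument \cite{Schoenberg}.
\end{proof}

\section{Ordered rows}\label{sec:ordered}

In this section we assume (P1). If no graph with a nonzero coefficient has a
vertex of degree at least two, then $\Lambda$ and $W$ are constant. We exclude
this case. For real $w>0$ in $X$, we then have
\begin{equation}\label{eq:J}
 D\cL(w)\eta(y)=\int J_w(y,y')\eta(y')\,d\mu(y'),
\end{equation}
where $J_w$ is continuous, symmetric and strictly positive. Indeed, $2J_w$ is
the kernel of the second derivative of $\sum_i\beta_i\sum_at_a(H_i;w)$.
Vertices of degree one contribute nothing to it. Each other vertex
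contributes $\beta_i\ge0$ times a positive kernel.

Let $\mathcal M$ be the set of real elements of $\cZ$ that maximize $\Phi$. By
Lemmas~\ref{lem:fredholm} and~\ref{lem:first}, it is compact and contains
$\Omega$.

\begin{lemma}\label{lem:perron}
For $z_0=w\in\mathcal M$, the space $\cN$ in \eqref{eq:kernel} is either
trivial or spanned by a strictly positive function.
\end{lemma}

\begin{proof}
By \eqref{eq:DPhi}, \eqref{eq:J} and maximality, the quadratic form
\[
 \eta\longmapsto\iint J_w(y,y')\eta(y)\eta(y')\,d\mu\,d\mu
 -\int\frac{\eta^2}{w(1-w)}\,d\mu
\]
is nonpositive on real continuous functions. It vanishes at each real
$\eta\in\cN$. If such an $\eta$ changed sign, the form would be positive at
$|\eta|$. Hence $\eta$ has one sign. By \eqref{eq:kernel} and \eqref{eq:J}, it
is either identically zero or nowhere zero. The real elements of $\cN$ thus
form a space of dimension at most one, and they span $\cN$.
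\end{proof}

\begin{proposition}\label{prop:ordered}
The set $\mathcal M$ is finite.
\end{proposition}

\begin{proof}
Otherwise its nonisolated points form a nonempty compact set. Choose $w$ in
this set with $\int w\,d\mu$ maximal. By Lemma~\ref{lem:fredholm}, the space
$\cN$ at $w$ is nontrivial, so it is spanned by some $\eta>0$. The
real-analytic arc
\[
 w(s)=\varphi(s\eta)=w+s\eta+O(s^2)
\]
contains all points of $\mathcal M$ near $w$. The analytic map
$s\mapsto G(w(s))$ therefore has zeros accumulating at $0$, and it vanishes
identically. By \eqref{eq:DPhi}, $\Phi$ is constant along the arc. So the arc
consists of nonisolated points of $\mathcal M$. But
$\int w(s)\,d\mu>\int w\,d\mu$ for small $s>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}\textup{(i)}]
By Proposition~\ref{prop:ordered}, $\Omega$ is finite. Let $w,w'$ be distinct
rows, and write $w\vee w'$ and $w\wedge w'$ for their maximum and minimum. For
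any points $x_1,\dots,x_j$,
\[
 \prod_c(w\vee w')(x_c)+\prod_c(w\wedge w')(x_c)\ge\prod_cw(x_c)+\prod_cw'(x_c).
\]
To see this, let $A\ge A'$ be the products of $w$ and $w'$ over the points
where $w\ge w'$, and let $B\le B'$ be their products over the other points.
The difference of the two sides is $(A-A')(B'-B)$. It vanishes for $j=1$, and
it is positive if $w-w'$ takes both signs at the chosen points. Also,
$h(w\vee w')+h(w\wedge w')=h(w)+h(w')$.

If $w-w'$ changed sign, (P1) would therefore give
$\Phi(w\vee w')+\Phi(w\wedge w')>\Phi(w)+\Phi(w')$, contrary to
Lemma~\ref{lem:first}. So we may assume $w\ge w'$. Integrating \eqref{eq:J}
along the segment from $w'$ to $w$ gives $\cL(w)>\cL(w')$, and hence $w>w'$
everywhere. Numbering the rows in increasing order shows that $W$ is nested.
\end{proof}

\section{Analytic continuation of the rows}\label{sec:complex}

Without (P1), the rows need not be ordered, and we use
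Lemma~\ref{lem:second}. For $z,z'\in X$, set
\[
 \ell(z,z')=\Lambda(z,\overline{z'}),\qquad
 \cK(z,z')=\frac{e^{-N(z,\overline{z'})}}{1+e^{\ell(z,z')}},
\]
where $\cK$ is defined when $\ell(z,z')\notin\Sigma$. Both kernels are
Hermitian, holomorphic in $z$ and antiholomorphic in $z'$. Since $\ell(z,z)$
is real, $\cK$ has no pole on the diagonal. On $\Omega\times\Omega$ it is the
positive semidefinite kernel of Lemma~\ref{lem:second}.

\subsection{A complex space without poles}

\begin{lemma}\label{lem:continuation}
There is a closed set $Y\subset X$ with $\Omega\subset Y\subset\cZ$ such that
\begin{equation}\label{eq:nopoles}
 \ell(z,z')\notin\Sigma\qquad(z,z'\in Y).
\end{equation}
Moreover, $Y$ is a complex space whose inclusion in $X$ is holomorphic.
\end{lemma}

\begin{proof}
Call a subset of $\cZ$ admissible if $\cK$ is defined and positive
semidefinite on it. This is a condition on finite subsets, and $\Omega$ is
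admissible. By Zorn's lemma, $\Omega$ lies in a maximal admissible set $Y$,
which satisfies \eqref{eq:nopoles}.

\smallskip
\noindent\textit{Step 1. The set $Y$ is closed.}
Let $z_n\in Y$ converge to $z$, so that $z\in\cZ$. For $z'\in Y$,
\[
 |\cK(z_n,z')|^2\le\cK(z_n,z_n)\,\cK(z',z'),
\]
and the right side is bounded in $n$. The numerator of $\cK(z_n,z')$ has a
nonzero limit, so $\ell(z,z')\notin\Sigma$. By continuity $Y\cup\{z\}$ is
admissible, and hence $z\in Y$.

\smallskip
\noindent\textit{Step 2. A local analytic hull.}
Fix $z_0\in Y$, and take $\cN$ and $\varphi$ from Lemma~\ref{lem:fredholm}. If
$\cN=\{0\}$, then $z_0$ is isolated. Otherwise choose a polydisc
$\Delta\subset\cN$ about $0$ so small that $\varphi$ is bounded on $\Delta$ and
$\cK(\varphi(\zeta),\varphi(\zeta'))$ is defined and bounded on
$\Delta\times\Delta$. Let $\mathcal B$ be the Hilbert space of square
integrable holomorphic functions on $\Delta$. Let
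$\mathsf e_\zeta\in\mathcal B$ be its reproducing vectors, so that
$f(\zeta)=\langle f,\mathsf e_\zeta\rangle$. Put
\[
 A=\varphi^{-1}(Y),\qquad
 A'=\{\zeta\in\Delta:f(\zeta)=0\text{ for all }f\in\mathcal B
 \text{ with }f|_A=0\}.
\]
By Theorem~B(i), $A'$ is an analytic set containing $A$. For $\zeta\in A'$,
the vector $\mathsf e_\zeta$ lies in the closed span $\mathcal B_A$ of
$\{\mathsf e_a:a\in A\}$. For each $y\in\Omega$, the bounded holomorphic
function $\zeta\mapsto G(\varphi(\zeta))(y)$ vanishes on $A$. Hence
$\varphi(A')\subset\cZ$.

\smallskip
\noindent\textit{Step 3. The hull is contained in $Y$.}
Let $\mathcal H$ be the reproducing kernel Hilbert space of $\cK$ on $Y$. It
contains the functions $\cK_{z'}=\cK(\cdot,z')$, and
$\langle\cK_{z'},\cK_z\rangle=\cK(z,z')$. The integral operator $T$ on
$\mathcal B$ with kernel $\cK(\varphi(\zeta),\varphi(\zeta'))$ is bounded, and
\[
 \langle T\mathsf e_{\zeta'},\mathsf e_\zeta\rangle
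 =\cK(\varphi(\zeta),\varphi(\zeta')).
\]
For finite sums over $a\in A$, it follows that
$\|\sum c_a\cK_{\varphi(a)}\|^2\le\|T\|\,\|\sum c_a\mathsf e_a\|^2$. So there
is a bounded operator $B:\mathcal B\to\mathcal H$ that vanishes on
$\mathcal B_A^\perp$ and satisfies $B\mathsf e_a=\cK_{\varphi(a)}$ for
$a\in A$. By continuity, $\langle Bf,Bf'\rangle=\langle Tf,f'\rangle$ for
$f,f'\in\mathcal B_A$. In particular,
\begin{equation}\label{eq:gram1}
 \langle B\mathsf e_{\zeta'},B\mathsf e_\zeta\rangle
 =\cK(\varphi(\zeta),\varphi(\zeta'))\qquad(\zeta,\zeta'\in A').
\end{equation}

Now fix $z'\in Y$. The function
$\zeta\mapsto\langle\cK_{z'},B\mathsf e_\zeta\rangle=(B^*\cK_{z'})(\zeta)$
belongs to $\mathcal B$. Since polynomials are bounded on $\varphi(\Delta)$,
so does
\[
 \zeta\longmapsto\langle\cK_{z'},B\mathsf e_\zeta\rangle
 \bigl(1+e^{\ell(\varphi(\zeta),z')}\bigr)-e^{-N(\varphi(\zeta),\overline{z'})}.
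\]
This function vanishes on $A$, and therefore on $A'$. As the exponential does
not vanish, we obtain $\ell(\varphi(\zeta),z')\notin\Sigma$ and
\begin{equation}\label{eq:gram2}
 \langle\cK_{z'},B\mathsf e_\zeta\rangle=\cK(\varphi(\zeta),z')
 \qquad(\zeta\in A',\ z'\in Y).
\end{equation}
By \eqref{eq:gram1} and \eqref{eq:gram2}, $\cK$ is a Gram kernel on
$Y\cup\varphi(A')$. This set is thus admissible, and maximality gives $A'=A$.

Consequently $z\mapsto\Pi(z-z_0)$ maps a neighborhood of $z_0$ in $Y$
homeomorphically onto an open part of the analytic set $A$, with inverse
$\varphi$. The transitions between such charts are restrictions of
holomorphic maps. They make $Y$ a complex space.
\end{proof}

\subsection{Holomorphic discs and boundary values}

\begin{lemma}\label{lem:disc}
If $Y$ is not discrete, there is a holomorphic map $\gamma:\D\to Y$ such that
\[
 \sup_{0\le s<1}\|\gamma(se^{i\theta})\|=\infty\qquad\text{for almost every }\theta.
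\]
\end{lemma}

\begin{proof}
Take an irreducible component of $Y$ of positive dimension. Some evaluation
$z\mapsto z(y)$ is nonconstant on it. Passing repeatedly to irreducible
components of level sets of evaluations, we reach a closed irreducible
subspace of dimension one. Theorem~B(ii) gives a connected Riemann surface
$M$ and a proper holomorphic map $\iota:M\to Y$ with finite fibers. Since $Y$
is closed, Lemma~\ref{lem:fredholm} shows that preimages of bounded sets
under $\iota$ are relatively compact.

Some evaluation is nonconstant on $M$, and it omits $0$ and $1$. By Picard's
theorem and uniformization, there is a universal covering $\chi:\D\to M$. Set
$\gamma=\iota\circ\chi$.

Suppose that $\gamma$ is bounded on each radius ending in a set $E$ of
positive measure. Each such radius is mapped by $\chi$ into a compact subset
of $M$. A Stolz angle lies within bounded Poincar\'e distance of its radius,
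and the Poincar\'e metric of $M$ is complete. So $\gamma$ is bounded in Stolz
angles at the points of $E$. Apply Theorem~A(ii) to
$\zeta\mapsto\gamma(\zeta)(y)$ for all $y$ in a countable dense subset of
$\Omega$. We obtain $e^{i\theta}\in E$ at which all these functions have
radial limits.

The cluster set of $\chi(se^{i\theta})$ as $s\uparrow1$ is nonempty, compact
and connected, and $\iota$ maps it to a single point. Since the fibers of
$\iota$ are finite, $\chi(se^{i\theta})$ converges in $M$. The end of the
radius then lies in one sheet over an evenly covered neighborhood of the
limit, so $se^{i\theta}$ converges in $\D$. This is impossible.
\end{proof}

\begin{lemma}\label{lem:rigidity}
Let $\gamma:\D\to Y$ be holomorphic, and let $Y'$ be a connected component of
$Y$. At least one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.7em]
\item For each $\zeta\in\D$, the number $\ell(\gamma(\zeta),z)$ is independent
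of $z\in Y'$.
\item For almost every $\theta$ and all compact $Q\subset Y'$, the set
$\{\ell(\gamma(se^{i\theta}),z):0\le s<1,\ z\in Q\}$ is relatively compact in
$\C\setminus\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varpi:\D\to\C\setminus\Sigma$ be a universal covering. Fix $z_0\in Y'$.
By \eqref{eq:nopoles}, there is a holomorphic $u_{z_0}:\D\to\D$ with
$\varpi\circ u_{z_0}=\ell(\gamma(\cdot),z_0)$. We claim that for each
$z\in Y'$, the function $\ell(\gamma(\cdot),z)$ has a lift $u_z:\D\to\D$ with
\begin{equation}\label{eq:lifts}
 \sup_{\zeta\in\D}d_\D\bigl(u_z(\zeta),u_{z_0}(\zeta)\bigr)\le d_{Y'}(z,z_0)+1.
\end{equation}
Indeed, let $g:\D\to Y'$ be holomorphic. The function
$(\zeta,\xi)\mapsto\ell(\gamma(\zeta),g(\bar\xi))$ is holomorphic on the
bidisc and omits $\Sigma$. Any lift of its restriction to one value of $\xi$
extends to a lift on the bidisc. The Schwarz--Pick lemma applies to this lift
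in the variable $\xi$, for each fixed $\zeta$. Repeating this along a chain of
discs from $z_0$ to $z$ proves \eqref{eq:lifts}.

By Theorem~A(i), $u_{z_0}$ has radial limits almost everywhere. Suppose that
they have modulus one on a set of positive measure. By \eqref{eq:lifts}, the
bounded function $u_z-u_{z_0}$ has radial limit zero on that set. Hence
$u_z=u_{z_0}$ for every $z\in Y'$, and (a) holds.

Otherwise, for almost every $\theta$, the values $u_{z_0}(se^{i\theta})$ stay
in a compact subset of $\D$. By Theorem~B(iii), the right side of
\eqref{eq:lifts} is bounded for $z\in Q$. So the values $u_z(se^{i\theta})$,
$z\in Q$, also stay in a compact subset of $\D$. Applying $\varpi$ gives (b).
\end{proof}

\subsection{Finiteness of the space of rows}

\begin{proposition}\label{prop:discrete}
Under \textup{(P2)}, the space $Y$ is discrete.
\end{proposition}

\begin{proof}
Suppose not, and take $\gamma$ from Lemma~\ref{lem:disc}.

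\smallskip
\noindent\textit{Step 1. The unbounded part is finite dimensional.}
The components of $Y$ are open and closed. Finitely many of them meet the
compact set $\Omega$, and they partition it into open and closed sets
$\Omega_1,\dots,\Omega_n$. Since $\gamma(\zeta)\in\cZ$ and rows are real,
\[
 \gamma(\zeta)(y)=\sigma\bigl(\ell(\gamma(\zeta),w_y)\bigr)\qquad(y\in\Omega).
\]
Apply Lemma~\ref{lem:rigidity} to the component containing $\Omega_j$. In case
(a), each function $\gamma(\zeta)$ is constant on $\Omega_j$. In case (b), for
almost every $\theta$, the functions $\gamma(se^{i\theta})$ are uniformly
bounded on $\Omega_j$. Thus, for almost every $\theta$, the curve
$s\mapsto\gamma(se^{i\theta})$ stays within bounded distance of the
finite-dimensional space spanned by
$\mathbf1_{\Omega_1},\dots,\mathbf1_{\Omega_n}$.

\smallskip
\noindent\textit{Step 2. Pairing the disc with itself.}
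For almost every $\theta$,
\begin{equation}\label{eq:self}
 \sup_{0\le s<1}\bigl|\ell(\gamma(se^{i\theta}),z)\bigr|<\infty
 \qquad\text{for all }z\in\gamma(\D).
\end{equation}
To see this, apply Lemma~\ref{lem:rigidity} to the component containing
$\gamma(\D)$. Case (b) gives \eqref{eq:self} directly. In case (a),
$\ell(\gamma(\zeta),\gamma(\zeta'))$ is independent of $\zeta'$. Since $\ell$ is
Hermitian, it is then constant.

\smallskip
\noindent\textit{Step 3. The leading term.}
Fix $\theta$ for which the conclusions of Steps~1 and~2 and of
Lemma~\ref{lem:disc} hold. Choose $z_k=\gamma(s_ke^{i\theta})$ with
$\|z_k\|\to\infty$. By Step~1, after passing to a subsequence,
$z_k/\|z_k\|\to v$ in $X$, with $\|v\|=1$.

By (P2), $\Lambda$ has degree at most $r-2$ in each argument. Let $\Lambda^+$
be its part of degree $r-2$ in the first argument, and $\Lambda^{++}$ its part
of degree $r-2$ in both. Dividing \eqref{eq:self} by $\|z_k\|^{r-2}$ shows that
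\[
 \Lambda^+(v,\bar z)=0\qquad\text{for all }z\in\gamma(\D).
\]
Now take $z=z_k$, divide by $\|z_k\|^{r-2}$, and let $k\to\infty$. This gives
$\Lambda^{++}(v,\bar v)=0$.

Only edges whose two endpoints have degree $r-1$ contribute to
$\Lambda^{++}$. By (P2), these are the edges of $K_r$. If $\beta\ne0$ is the
coefficient of $K_r$, then
\[
 \Lambda^{++}(v,\bar v)=\beta\binom r2\int\prod_{c=1}^{r-2}|v(x_c)|^2
 \prod_{c<d}W(x_c,x_d)\prod_{c=1}^{r-2}d\mu(x_c).
\]
The integral is positive, because $W>0$, $v\ne0$, and $\mu$ has full support.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}\textup{(ii)}]
By Lemma~\ref{lem:continuation} and Proposition~\ref{prop:discrete}, $\Omega$
is a compact subset of a discrete space. Hence it is finite.
\end{proof}

\section{Multipliers and constrained problems}\label{sec:multipliers}

We no longer assume (O1)--(O2). In this section $\cC$ denotes either the set
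of all graphons on $(\Omega,\mu)$ or the set of those with edge density
$\rho\in(0,1)$.

\subsection{Existence of multipliers}

\begin{lemma}\label{lem:pointwise}
Let $\Theta$ be a bounded symmetric kernel. If $W$ maximizes
$S+\langle\Theta,\cdot\rangle$ on $\cC$, then $W=\sigma(\alpha+\Theta)$ for a
constant $\alpha$, which is zero if $\cC$ is the set of all graphons.
\end{lemma}

\begin{proof}
In the first case take $\alpha=0$. In the second, choose $\alpha$ so that
$\sigma(\alpha+\Theta)$ has edge density $\rho$. By strict concavity of $h$,
this graphon is the unique maximizer of
$S+\langle\alpha+\Theta,\cdot\rangle$ among all graphons. The term
$\langle\alpha,\cdot\rangle$ is constant on $\cC$.
\end{proof}

\begin{lemma}\label{lem:multiplier}
Let $U=S+\alpha_0t(K_2,\cdot)$, $\kappa\in\{1,-1\}$, $W\in\cC$ and
$\Theta=\nabla t(H,W)$. Suppose that $W$ maximizes $U$ among the $W'\in\cC$
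with $\kappa(t(H,W')-t(H,W))\ge0$. Suppose also that
\begin{equation}\label{eq:slater}
 \kappa\langle\Theta,W''-W\rangle>0\qquad\text{for some }W''\in\cC.
\end{equation}
Then $W=\sigma(\alpha+\beta\Theta)$ for constants $\alpha,\beta$ with
$\kappa\beta\ge0$. If $\cC$ is the set of all graphons, then
$\alpha=\alpha_0$.
\end{lemma}

\begin{proof}
No $W'\in\cC$ satisfies both $U(W')>U(W)$ and
$\kappa\langle\Theta,W'-W\rangle>0$. Otherwise, by concavity of $U$, the
graphon $W+\lambda(W'-W)$ would contradict maximality for small $\lambda>0$.
Hence the convex set
\[
 \{(a,b):a\le U(W')-U(W),\ b\le\kappa\langle\Theta,W'-W\rangle
 \text{ for some }W'\in\cC\}
\]
misses the open positive quadrant. Separation gives
$\lambda_0,\lambda_1\ge0$, not both zero, with
\[
 \lambda_0\bigl(U(W')-U(W)\bigr)+\lambda_1\kappa\langle\Theta,W'-W\rangle\le0
 \qquad(W'\in\cC).
\]
By \eqref{eq:slater}, $\lambda_0>0$. Set $\beta=\kappa\lambda_1/\lambda_0$ and
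apply Lemma~\ref{lem:pointwise}.
\end{proof}

\begin{lemma}\label{lem:monotone}
The function $s_H(\rho,\cdot)$ is nondecreasing on $[\tau_-,\rho^m]$,
nonincreasing on $[\rho^m,\tau_+]$, and positive on $(\tau_-,\tau_+)$. For
$\tau=\rho^m$, the only maximizer is the constant $\rho$.
\end{lemma}\begin{proof}
If $W$ has edge density $\rho$, then $S(W)\le h(\rho)$, with equality only for
the constant. Along the segment $(1-\lambda)W+\lambda\rho$, the edge density is
fixed and the $H$-density takes all values between $t(H,W)$ and $\rho^m$. The
entropy is at least $(1-\lambda)S(W)+\lambda h(\rho)$. This lower bound is at
least $S(W)$, and it is positive for $\lambda>0$.
\end{proof}

\begin{lemma}\label{lem:triangle}
Let $H=K_3$ and $\rho^3<\tau<\tau_+$, and let $W$ be a maximizer in
\eqref{eq:micro}. Then \eqref{eq:slater} holds with $\kappa=1$ and with $\cC$
the set of graphons of edge density $\rho$.
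\end{lemma}

\begin{proof}
Here $\nabla t(K_3,W)=3\Gamma$, where $\Gamma(x,y)=\langle w_x,w_y\rangle$.
Suppose that \eqref{eq:slater} fails. Then $W$ maximizes
$\langle\Gamma,\cdot\rangle$ on $\cC$, so there is a constant $c$ with
\begin{equation}\label{eq:bathtub}
 W=1\text{ a.e. on }\{\Gamma>c\},\qquad W=0\text{ a.e. on }\{\Gamma<c\}.
\end{equation}
Let $A=\{0<W<1\}$ and $A_x=\{y:(x,y)\in A\}$. Then $\Gamma=c$ almost everywhere
on $A$.

\smallskip
\noindent\textit{Step 1. Both $A$ and its complement have positive measure.}
The first assertion follows from $S(W)>0$. If $A$ had full measure, then
$\Gamma$ would be constant. The self-adjoint operator with kernel $W$ has
square with kernel $\Gamma$, so it would annihilate all functions of mean
zero. Then $W$ would be constant, contrary to $\tau>\rho^3$.

\smallskip
\noindent\textit{Step 2. Some triangles have two edges in $A$.}
We claim that
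\[
 D(A):=\iiint\mathbf1_A(x,y)\mathbf1_A(x,y')W(y,y')\,d\mu\,d\mu\,d\mu>0.
\]
Suppose that $D(A)=0$. For almost every $x$, \eqref{eq:bathtub} then gives
$\langle w_y,w_{y'}\rangle\le c$ for almost all $y,y'\in A_x$. This closed
condition extends to all pairs in the support of the distribution of $w_y$,
$y\in A_x$, in $L^2(\mu)$. In particular, $\|w_y\|_2^2\le c$ for almost every
$y\in A_x$. By symmetry, for almost every $(x,y)\in A$,
\[
 \|w_x\|_2^2\le c,\qquad\|w_y\|_2^2\le c,\qquad\langle w_x,w_y\rangle=c.
\]
Hence $w_x=w_y$, and so $W(y,y')=W(x,y')>0$ for almost every $y'\in A_x$.
This contradicts $D(A)=0$.

\smallskip
\noindent\textit{Step 3. A better competitor.}
Choose $\delta>0$ such that $A'=\{\delta\le W\le1-\delta\}$ satisfies
$D:=D(A')>0$. On $\Omega\times\{-1,1\}$, with uniform measure on the second
factor, define for small $\varepsilon>0$
\[
 W_\varepsilon\bigl((x,a),(y,b)\bigr)=W(x,y)+\varepsilon(a+b)\mathbf1_{A'}(x,y).
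\]
Terms that are odd in the signs integrate to zero. Therefore
\[
 t(K_2,W_\varepsilon)=\rho,\qquad t(K_3,W_\varepsilon)=\tau+3D\varepsilon^2,\qquad
 S(W_\varepsilon)\ge S(W)-C\varepsilon^2.
\]
Put $\lambda=D\varepsilon^2$ and $W'=(1-\lambda)W_\varepsilon+\lambda\rho$. This
graphon has edge density $\rho$. Since $|W'-W_\varepsilon|\le\lambda$, its
triangle density is at least $\tau$. Off $A$ we have
$W_\varepsilon\in\{0,1\}$, and so
$h(W')\ge\min\{\rho,1-\rho\}\lambda\log(1/\lambda)$ there. Using Step~1, and
concavity of $h$ on $A$, we find $c'>0$ with
\[
 S(W')\ge(1-\lambda)\bigl(S(W)-C\varepsilon^2\bigr)+c'\lambda\log(1/\lambda).
\]
For small $\varepsilon$ this exceeds $S(W)$, contrary to
Lemma~\ref{lem:monotone}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:micro}]
Differentiability almost everywhere, and the case $\tau=\rho^m$, follow from
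Lemma~\ref{lem:monotone}. Let $\tau\ne\rho^m$. Put $\Theta=\nabla t(H,W)$, and
let $\cC$ be the set of graphons of edge density $\rho$. We first show that
\begin{equation}\label{eq:micro-EL}
 W=\sigma(\alpha+\beta\Theta),\qquad\text{with }\beta\ge0\text{ if }\tau>\rho^m.
\end{equation}
In case (i), this follows from Lemmas~\ref{lem:multiplier}--\ref{lem:triangle}
with $\kappa=1$ and $\alpha_0=0$.

In cases (ii) and (iii), set $\beta=-\partial_\tau s_H(\rho,\tau)$. Its sign is
given by Lemma~\ref{lem:monotone}. For $W'\in\cC$ and
$W_\lambda=W+\lambda(W'-W)$, as $\lambda\downarrow0$,
\begin{align*}
 S(W)+\lambda\bigl(S(W')-S(W)\bigr)&\le S(W_\lambda)
 \le s_H\bigl(\rho,t(H,W_\lambda)\bigr)\\
 &=S(W)-\lambda\beta\langle\Theta,W'-W\rangle+o(\lambda).
\end{align*}
So $W$ maximizes $S+\beta\langle\Theta,\cdot\rangle$ on $\cC$, and
Lemma~\ref{lem:pointwise} gives \eqref{eq:micro-EL}.

Since $\tau\ne\rho^m$, the graphon $W$ is not constant. By
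\eqref{eq:micro-EL}, $\beta\ne0$, and $\Theta$ is linearly independent of
$\nabla t(K_2,W)=1$. Thus (O1)--(O2) hold for
$P=\alpha t(K_2,\cdot)+\beta t(H,\cdot)$ with both densities constrained.
Condition (P1) holds in cases (i) and (iii), and (P2) holds in case (ii).
Theorem~\ref{thm:structure} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tails}]
Let $W$ be a minimizer and $\Theta=\nabla t(H,W)$. We apply
Lemma~\ref{lem:multiplier} with $\alpha_0=\logit p$ and with $\cC$ the set of
all graphons.

For the upper tail, $W\ge p$, since otherwise $\max\{W,p\}$ would be feasible
with smaller $I_p$. Hence $\Theta>0$. Also $W\not\equiv1$, because the constant
$\tau^{1/m}$ is feasible and has smaller $I_p$ than the constant $1$. Thus
\eqref{eq:slater} holds with $\kappa=1$ and $W''=1$.

For the lower tail, $t(H,W)>0$, since otherwise a small step from $W$ toward
the constant $p$ would remain feasible and decrease $I_p$. Thus
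$\langle\Theta,W\rangle=m\,t(H,W)>0$, and \eqref{eq:slater} holds with
$\kappa=-1$ and $W''=0$.

In both cases $\Theta\ne0$ and $W=\sigma(\alpha_0+\beta\Theta)$ with
$\kappa\beta\ge0$. Here $\beta\ne0$, because the constant $p$ is not feasible.
Conditions (O1)--(O2) hold for $P=\alpha_0t(K_2,\cdot)+\beta t(H,\cdot)$ with
only the $H$-density constrained. We have (P1) for the upper tail and (P2)
for the lower tail of a complete graph, so Theorem~\ref{thm:structure}
applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ergm}]
A maximizer $W$ satisfies (O2) with $\cI=\varnothing$. By concavity of $S$
along segments starting at $W$, it also maximizes
$S+\langle\sum_i\beta_i\nabla t(H_i,W),\cdot\rangle$ among all graphons.
Lemma~\ref{lem:pointwise} gives (O1), and Theorem~\ref{thm:structure}(ii)
applies.
\end{proof}

\section{Remarks and examples}\label{sec:remarks}

\subsection{Remarks on the assumptions}

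\begin{remark}
Differentiability in Theorem~\ref{thm:micro} serves only to produce finite
multipliers. For complete $H$ and $\tau<\rho^m$, Lemma~\ref{lem:multiplier}
with $\kappa=-1$ produces them whenever \eqref{eq:slater} holds. So a
maximizer that is not multipodal must minimize
$\langle\nabla t(H,W),\cdot\rangle$ among graphons of edge density $\rho$.
That is, it must be a critical point of the problem of minimizing the clique
density at fixed edge density. We have not excluded such maximizers, and they
can occur only for a null set of $\tau$.
\end{remark}

\begin{remark}
Condition (P2) enters only in Step~3 of Proposition~\ref{prop:discrete}. The
rest of Section~\ref{sec:complex} is valid for arbitrary graphs and
coefficients. In general, however, $\Lambda^{++}(v,\bar v)$ can vanish for
$v\ne0$, and a further argument is needed.
\end{remark}

\begin{remark}
The proofs give no bound on the number of blocks. For edges and triangles
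there is no bound independent of $(\rho,\tau)$, by the description of the
phases near the lower boundary in \cite{RS24}.
\end{remark}

\subsection{A periodic example}

The next example shows that Theorem~\ref{thm:structure} fails if (O2) is
omitted.

\begin{example}\label{ex:periodic}
For all sufficiently large $|\beta|$, of either sign, there are $\alpha\in\R$
and a continuous graphon on $\R/\mathbb Z$ that satisfies \textup{(O1)} for
$P=\alpha t(K_2,\cdot)+\frac\beta3t(K_3,\cdot)$ and is not multipodal.
\end{example}

\begin{proof}
We seek $W(x,y)=g(x-y)$ with $g$ even. Then (O1) becomes
$\logit g=\alpha+\beta\,g*g$. Write $\varepsilon=1/\beta$ and
$g=\frac12+\varepsilon u$, where $u$ lies in the Banach space of continuous
even functions of mean zero. Since $\alpha$ is free, it suffices to solve
\[
 \Pi_0\bigl[\varepsilon^{-1}\logit(\tfrac12+\varepsilon u)\bigr]-u*u=0,
\]
where $\Pi_0$ subtracts the mean. The left side extends smoothly to
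$\varepsilon=0$, where it equals $4u-u*u$ and vanishes at $u_0=8\cos2\pi x$.
The linearization $v\mapsto4v-2u_0*v$ acts as $-4$ on $\cos2\pi x$ and as $4$
on the other Fourier modes, so it is invertible. The implicit function
theorem gives a solution near $u_0$ for small $|\varepsilon|$. Its first
Fourier coefficient is nonzero, so all rows of $W$ are distinct.
\end{proof}

\end{document}
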